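\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\D}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\Ol}{\mathcal O^{\log}}
\newcommand{\Ran}{\mathbb R_{\mathrm{an}}}
\newcommand{\Rexp}{\mathbb R_{\mathrm{an},\exp}}
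\newcommand{\df}{\mathrm{def}}
\newcommand{\db}{\bar\partial}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title{Logarithms and coherent cohomology in o-minimal geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Definable coherent cohomology differs from algebraic cohomology already on the affine line, and it has been understood only for curves. We show that in $\mathbb R_{\mathrm{an}}$ the difference disappears, in all dimensions, once logarithms are adjoined to the structure sheaf. The resulting theory agrees with Zariski cohomology on every complex variety, and commutes with direct images under every morphism. It satisfies Cartan's theorem~B on convex domains, strictly pseudoconvex domains and analytic polyhedra, although not on all pseudoconvex domains. As an application, Cousin problems posed in $\mathbb R_{\mathrm{an}}$ on these domains can be solved in $\mathbb R_{\mathrm{an},\exp}$. The proofs rest on a Dolbeault lemma for the definable site, which comes from a valuation-theoretic description of holomorphic germs.
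\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The o-minimal GAGA theorem of Bakker, Brunebarbe and Tsimerman \cite{BBT}, which grew out of the definable complex analysis of Peterzil and Starchenko \cite{PS}, embeds the coherent sheaves on a complex variety fully faithfully among the definable coherent sheaves. Unlike Serre's theorem, it needs no properness. But Serre also compares higher cohomology, and this half of GAGA is lost: Dembner \cite{Dem} showed that $H^1(\A^1,\cO)$ is infinite-dimensional in $\Ran$. He also proved Cartan's theorem~B for noncompact curves without punctures, by methods special to one variable.

The classes on $\A^1$ have a simple source. Each of them is solved near infinity by a function $f\log z$, and the logarithm is not definable in $\Ran$. In this paper we show that, in every dimension, missing logarithms are the only obstruction. We work in $\Ran$ and let $\Ol$ be the sheaf obtained from the definable structure sheaf by adjoining the logarithms of all units. It is faithfully flat over $\cO$, and its sections are definable in $\Rexp$. We write $\cF^{\log}$ for the extension of scalars of a sheaf $\cF$ to $\Ol$.

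\begin{mainthm}\label{thm:A}
Let $X$ be a separated scheme of finite type over $\C$, and let $\cF$ be a quasi-coherent sheaf on $X$.
\begin{enumerate}
\item The natural map $H^q(X,\cF)\to H^q(X^{\df},\cF^{\log})$ is an isomorphism for all $q$.
\item For every morphism $f\colon X\to Y$ of such schemes, the natural map $(R^qf_*\cF)^{\log}\to R^qf^{\df}_*(\cF^{\log})$ is an isomorphism for all $q$.
\item The functor $D^b(\operatorname{Coh}X)\to D(\Ol_X)$ is fully faithful.
\end{enumerate}
\end{mainthm}

Neither $X$ nor $f$ is assumed to be proper, smooth or reduced. Without logarithms, all three statements fail for $\A^1$.

The same sheaf has a Stein theory. Let $X\subseteq\C^n$ be a closed analytic subspace, for instance any Stein manifold. Given a compact definable subset $T$ of a finite-dimensional space of holomorphic functions on $X$, put
\[ X_T=\{x\in X: f(x)\neq0\text{ for all }f\in T\}. \]
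We call a bounded union of connected components of $X_T$ a \emph{basic open set}. When $X$ is algebraic and $T$ consists of regular functions, we allow unbounded unions as well.

\begin{mainthm}\label{thm:B}
Let $U\subseteq X$ be a basic open set. Let $\cF$ be a coherent analytic sheaf on $X$, or a coherent algebraic sheaf if $U$ is unbounded. Then
\[ H^q(U,\cF^{\log})=0\qquad\text{for all }q>0. \]
The following open sets are basic:
\begin{enumerate}
\item Definable convex open subsets of $\C^n$, and products of definable open subsets of $\C$.
\item Analytic polyhedra $\{|f_1|<1,\dots,|f_k|<1\}\Subset X$.
\item Relatively compact strictly pseudoconvex domains with subanalytic $C^2$ boundary in a Stein manifold $X$, after shrinking $X$.
\end{enumerate}
\end{mainthm}

Both theorems have consequences for the usual definable structure sheaf.

\begin{corollary}\label{cor:main}\leavevmode
\begin{enumerate}
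\item In the setting of Theorem~\ref{thm:B}, every $\Ran$-definable class in $H^q(U,\cF)$ with $q>0$ becomes zero in $\Rexp$.
\item In the setting of Theorem~\ref{thm:A}, there is a natural decomposition
\[ H^q(X^{\df},\cF^{\df})=H^q(X,\cF)\oplus H^{q-1}(X^{\df},\cF^{\log}/\cF^{\df}), \]
and the second summand becomes zero in $\Rexp$.
\end{enumerate}
\end{corollary}

\begin{remark}
Section~\ref{sec:comments} shows that Theorem~\ref{thm:B} has real limits. Logarithms are needed even on the bidisk. ``Basic'' cannot be weakened to ``pseudoconvex'', and $\cF$ cannot be an arbitrary definable coherent sheaf.
\end{remark}

How does one compute cohomology on a site with so many open sets? Following Cluckers and Miller \cite{CM}, call a function \emph{constructible} if it is a polynomial in definable functions and logarithms of positive definable functions. Let $\cE^q$ be the sheaf of $(0,q)$-forms $\omega$ such that $\omega$ and $\db\omega$ have locally bounded constructible coefficients. Theorems~\ref{thm:A} and~\ref{thm:B} are deduced from the following local result, which is the heart of the paper.

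\begin{mainthm}\label{thm:C}
Let $M$ be a definable complex manifold of dimension $n$.
\begin{enumerate}
\item The sections of $\Ol$ are exactly the constructible holomorphic functions.
\item The sequence
\[ 0\to\Ol\to\cE^0\xrightarrow{\db}\cE^1\xrightarrow{\db}\cdots\xrightarrow{\db}\cE^n\to0 \]
is exact on the definable site of $M$, and each $\cE^q$ is acyclic.
\end{enumerate}
\end{mainthm}

\begin{remark}
The classical proof of the Dolbeault lemma is unavailable here, because a finite definable cover need not have a finite refinement by Stein sets. In fact the analogue of (2) for tempered forms is false when $n\geq2$ \cite[\S7.3]{KS}.
\end{remark}

\subsection{Previous work}

The closest result is Dembner's \cite{Dem}. His theorems on curves hold in more structures and for all definable coherent sheaves, so ours do not contain them. Esnault and Kerz \cite{EK} disproved the definable direct image theorem using a non-algebraic line bundle, which does not conflict with Theorem~\ref{thm:A}(2).

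The definition of $\Ol$ imitates that of Kato and Nakayama \cite{KN}. For a fixed log structure, the fact that logarithms cancel the extra cohomology of the real blow-up appears in \cite{IKN}, and a logarithmic $\db$-lemma appears in \cite{KMN}. Petit \cite{Pet} obtained a non-proper GAGA functor with tempered functions by restricting to a site of Stein sets; see also \cite{Sch}.

Huber, Kaiser and Oswal \cite{HKO} showed that constructible forms repair the subanalytic de Rham theorem. Li, Yang and Zhou \cite{LYZ} introduced a constructible Dolbeault complex and computed its cohomology for $\C^n$ and its configuration spaces. They also announce, with a sketch, that it computes Zariski cohomology on Zariski open subsets of $\C^n$. That comparison is made on the Zariski site. To reach definable sheaf cohomology one needs Theorem~\ref{thm:C}.

\subsection{Outline}

Section~\ref{sec:log} constructs $\Ol$ and recalls what we need about constructible functions. Section~\ref{sec:local} determines the stalks of $\Ol$ and proves a Poincar\'e lemma with parameters. Theorems~\ref{thm:C}, \ref{thm:A} and~\ref{thm:B} are proved in Sections~\ref{sec:dolbeault}, \ref{sec:gaga} and~\ref{sec:vanishing} respectively. Section~\ref{sec:comments} contains applications and counterexamples.

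\subsection*{Conventions}

``Definable'' means definable in $\Ran$, that is, globally subanalytic. On a definable space, $\cO$ is the definable structure sheaf of \cite{BBT}, and all sheaves and cohomology groups refer to finite definable open covers. The phrases ``locally bounded'' and ``locally uniformly'' refer to the Euclidean topology. Manifolds are Hausdorff.

\section{The logarithmic structure sheaf}\label{sec:log}

The argument has four steps.
\begin{enumerate}
\item Each stalk of $\cO$ is a ring of convergent power series over a valued field, and this field is built one generator at a time.
\item Integrating with respect to one generator produces nothing worse than a logarithm. Treating $z$ and $\bar z$ as independent variables, we obtain a Dolbeault lemma for real-analytic constructible forms.
\item Solving a Poisson equation replaces any closed form in $\cE^q$ by a real-analytic one. This proves Theorem~\ref{thm:C}.
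\item The global $\db$-equation is solved by integral formulas, and these preserve constructibility.
\end{enumerate}
This section sets up the language.

\subsection{Points of the definable site}

Sheaves on a definable space $X$ are the same as sheaves on its o-minimal spectrum $\widetilde X$, whose points are the ultrafilters $p$ of definable subsets of $X$ \cite{EJP}. Definable open sets are quasi-compact in $\widetilde X$, so cohomology commutes with filtered colimits. It vanishes above the real dimension \cite[\S4]{EJP}.

A property holds \emph{along} $p$ if it holds on a member of $p$, and \emph{near} $p$ if it holds on an open member. The \emph{dimension} of $p$ is the least dimension of a member. Every member contains an analytic cell of that dimension belonging to $p$. Since cells are connected, we have an \emph{identity principle}: an analytic function defined near $p\in\widetilde{\R^m}$, all of whose derivatives vanish along $p$, vanishes near $p$.

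Let $K_p$ be the field of germs along $p$ of definable complex-valued functions. It is algebraically closed. The bounded germs form a valuation ring, and we write $v$ for the valuation. A germ is \emph{small} if it tends to zero along $p$. Every bounded germ is a constant plus a small one, so the residue field is $\C$.

\subsection{Adjoining logarithms}

Let $X$ be a definable complex analytic space. Let $\cL(U)$ be the group of pairs $(g,\theta)$, where $g\in\cO(U)^\times$ and $\theta$ is a continuous argument of $g$. We think of the pair as $\log g=\log|g|+i\theta$. By covering $\C^\times$ with two slit planes, one sees that $\theta$ is definable, that $\cL\to\cO^\times$ is surjective, and that $\cL$ is a sheaf of $\Q$-vector spaces. Let $\cL_0\subseteq\cL$ be the subsheaf where $|g|$ and $|g|^{-1}$ are bounded. The logarithm is definable on slit annuli, so there is a natural map $\cL_0\to\cO$.

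\begin{definition}
We set
\[ \Ol_X=(\cO_X\otimes_\Q\operatorname{Sym}_\Q\cL)\,/\,(1\otimes\ell-\ell\otimes1:\ell\in\cL_0). \]
\end{definition}

This is functorial in $X$. On a manifold, sections of $\Ol$ can be evaluated as holomorphic functions. We will see that no information is lost in doing so.

\begin{lemma}\label{lem:stalk}
Let $\kappa(p)\subseteq K_p$ be the residue field of $\cO_p$. Choose units $g_i\in\cO_p$ whose values form a $\Q$-basis of $v(\kappa(p)^\times)$. Then $\Ol_p$ is the polynomial ring over $\cO_p$ on the $\log g_i$. In particular, $\Ol$ is faithfully flat over $\cO$, and $\Ol_Z=i^*\Ol_X$ for a closed immersion $i\colon Z\to X$.
\end{lemma}

\begin{proof}
The first claim holds because $\cL_p/\cL_{0,p}=v(\kappa(p)^\times)$. For the last, note that $\kappa(p)$ is the same for $Z$ and for $X$.
\end{proof}

\subsection{Constructible functions}

By analytic cell decomposition, a constructible function on an open set is analytic on a dense definable open subset, and its derivatives there are constructible. Call a function \emph{almost constructible} if it agrees almost everywhere with a constructible one. The derivatives of an almost constructible $C^1$ function are then almost constructible. We need two deeper facts. The first extends work of Lion and Rolin \cite{LR}.

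\begin{theorem}[{\cite[Theorem~1.3]{CM}}]\label{thm:CM}
Let $A$ be definable and let $f$ be constructible on $A\times\R^m$. If $f(x,\cdot)$ is integrable for every $x\in A$, then $x\mapsto\int f(x,y)\,dy$ is constructible.
\end{theorem}

\begin{lemma}\label{lem:growth}
Let $U\subseteq\R^m$ be definable and open, and let $\rho\colon U\to[1,\infty)$ be proper, continuous and definable. Every locally bounded constructible function $f$ on $U$ satisfies $|f|\leq C\rho^N$ almost everywhere, for some $C$ and $N$.
\end{lemma}

\begin{proof}
We use rectilinearization \cite[Theorems~0.1 and~4.4]{BM}, \cite{Par}. Given finitely many definable functions on $U$, it provides finitely many analytic maps $\phi\colon(0,1)^m\to U$ whose images cover $U$ up to a null set, with the following property. Each function pulls back to zero, or to a Laurent monomial times an analytic unit on a neighborhood of $[0,1]^m$. Thus we may assume that $\rho\circ\phi$ is $y^{-\delta}$ times a unit, with all $\delta_i\geq0$, and that
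\[ f\circ\phi=\sum_\alpha G_\alpha(y)(\log y)^\alpha, \]
where each $G_\alpha$ is an analytic function divided by a monomial.

Suppose $\delta_i=0$. As $y_i\to0$ with the other coordinates fixed, $\rho$ stays bounded, and so does $f$. The logarithms of the other coordinates are algebraically independent over meromorphic germs at the origin. Hence no $G_\alpha$ has a pole along $y_i=0$, and $G_\alpha$ vanishes there if $\alpha_i>0$. It follows that each term is bounded by a constant times a power of $y^{-\delta}$.
\end{proof}

\section{Local structure of holomorphic functions}\label{sec:local}

In this section we describe the stalks of $\cO$ and $\Ol$. The Weierstrass arguments are modeled on those of \cite{DD} and \cite{DMM}. The use of derivations to recognize holomorphic functions follows Wilkie \cite{Wil}.

\subsection{Closed subfields}

Fix $p\in\widetilde{\R^m}$ of dimension $d$, and put $K=K_p$. A convergent power series over $\C$ can be evaluated on any tuple of small elements of $K$.

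\begin{definition}
A subfield $L\subseteq K$ is \emph{closed} if it contains $\C$, is algebraically closed, and is stable under evaluation of convergent power series. We write $L\gen a$ for the smallest closed subfield containing $L$ and the tuple $a$.
\end{definition}

By \cite[Corollary~2.15]{DMM}, every definable function is piecewise a composition of field operations, roots and restricted analytic functions. So the coordinates generate $K$ as a closed field. After renumbering them, $p$ contains an analytic cell on which $x_1,\dots,x_d$ is a chart, and $K=\C\gen{x_1,\dots,x_d}$. We call the derivations $\sum c_j\,\partial/\partial x_j$, with $c_j\in K$, \emph{vector fields}. They obey the chain rule, so the kernel of a vector field is closed.

Let $L$ be closed and let $a\in K\setminus L$. We distinguish two cases.

\smallskip
\emph{Case I: some $b\in a+L$ has $v(b)\notin v(L^\times)$.} Fix such a $b$ and a compatible system of roots. A \emph{monomial of weight} $r\in\Q$ is an element $cb^r$ with $c\in L$. An \emph{expansion} is an expression
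\[ \mu_0\,G(\mu_1,\dots,\mu_k), \]
where $G$ is a convergent power series, the $\mu_i$ are monomials, and $\mu_1,\dots,\mu_k$ are small.

\smallskip
\emph{Case II: there is no such $b$.} Since the residue field is $\C$, every $b\in a+L$ can then be written
\begin{equation}\label{eq:recenter}
b=c\,(1+b'/c),\qquad c\in L,\quad b'=b-c,\quad b'/c\text{ small}.
\end{equation}
For any $b\in a+L$, an \emph{expansion in $b$} is an expression as above of the special form $c\,G(\psi,u)$. Here $c\in L$, $\psi$ is a small tuple from $L$, and $u$ is a small element of $L^\times b$.

\smallskip
In either case, give the $i$-th variable of $G$ the weight of $\mu_i$, and let $G_r$ be the part of $G$ of weight $r$. The \emph{components} of the expansion are the elements $\mu_0G_r(\mu)$.

\begin{lemma}\label{lem:expansion}\leavevmode
\begin{enumerate}
\item Each component is a monomial of the corresponding weight. An expansion equals zero if and only if all of its components do.
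\item Any finitely many nonzero elements of $L\gen a$ have expansions in a common $b$, each with $G(0)=1$.
\item The value group of $L\gen a$ is $v(L^\times)\oplus\Q v(b)$ in Case~I, and $v(L^\times)$ in Case~II.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with two facts about a convergent series $G(X)$ whose variables have rational weights. First, by Gordan's lemma, the monomials of weight zero form a finitely generated monoid, and those of weight $r$ form a finitely generated module over it. Hence
\begin{equation}\label{eq:gordan}
G_r=\sum_jX^{\gamma_j}H_j(X^{\delta_1},\dots,X^{\delta_s}),
\end{equation}
where the sum is finite, the $H_j$ converge, the $X^{\gamma_j}$ have weight $r$, and the $X^{\delta_i}$ are nonconstant of weight zero. Since $L$ is closed, this shows that components are monomials.

Second, for every sufficiently large finite set $S$ of weights,
\begin{equation}\label{eq:finite}
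G=\sum_{r\in S}G_rU_r,\qquad U_r(0)=1.
\end{equation}
Indeed, let $I$ be the ideal generated by all the $G_r$, and let $\mathfrak m$ be the maximal ideal. Then $G\in I$ by Krull's theorem, and $I\cap\mathfrak m^k\subseteq\mathfrak mI$ for some $k$ by Artin--Rees. For large $S$, the $G_r$ with $r\in S$ generate $I$, and $G-\sum_{r\in S}G_r$ lies in $I\cap\mathfrak m^k$. This gives \eqref{eq:finite}. In particular, an expansion with zero components is zero.

Let $R\subseteq L\gen a$ be the set of values of expansions. It is a ring. In Case~I, this is because a bounded monomial is either small or a constant plus a small element of $L$. In Case~II, suppose $b,b'\in a+L$ and $v(b')\geq v(b)$. If $b/e$ is small, then so are both terms of $b/e=b'/e+(b-b')/e$. So an expansion in $b$ is also an expansion in $b'$, and finitely many expansions can be rewritten using the same $u$.

Now take an expansion with a nonzero component, and choose $S$ to include it. We claim that its value has an expansion with $\mu_0\neq0$ and $G(0)=1$, and so is nonzero. In Case~I, the nonzero $G_r(\mu)$ have distinct valuations, and we factor the dominant one out of \eqref{eq:finite}.

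In Case~II, write $G_r(\psi,u)=g_ru^r$ with $g_r\in L$. Let $g$ be one of the $g_r$, $r\in S$, of least valuation, and write $g_r/g=c_r+\psi'_r$ with $c_r\in\C$ and $\psi_r'$ small. The series $\sum_{r\in S}(c_r+X'_r)Y^rU_r(X,Y)$ does not vanish identically on the $Y$-axis. Weierstrass preparation gives
\begin{equation}\label{eq:weier}
G(\psi,u)=g\,U(\psi,\psi',u)\,Q(u),\qquad U(0)\neq0,\quad Q\in L[Y]\text{ monic}.
\end{equation}
This is nonzero because $u\notin L$. Factoring $Q$ and applying \eqref{eq:recenter} to each linear factor proves the claim.

Thus $R$ is a field containing $a$, with the value group stated in (3). Each small element of $R$ is a series in small monomials without constant term, so $R$ is stable under convergent power series. By the implicit function theorem, $R$ is henselian. Its residue field is $\C$ and its value group is divisible, so it is algebraically closed. Therefore $R=L\gen a$.
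\end{proof}

\begin{lemma}\label{lem:exchange}
If $f\in L\gen a\setminus L$, then $a\in L\gen f$.
\end{lemma}

\begin{proof}
In Case~I, subtract from $f$ its component of weight zero. The dominant component now has nonzero weight. Taking a root, we find that $L\gen f$ contains an element $b'=b\,U(\mu_1,\dots,\mu_k)$ with $U(0)=1$. Write $b=b'(1+y)$ and $\mu_i=\mu_i'(1+y)^{r_i}$, where $r_i$ is the weight of $\mu_i$. The $\mu_i'$ are small and algebraic over $L(b')$. The small element $y$ satisfies
\[ (1+y)\,U\bigl(\mu_1'(1+y)^{r_1},\dots,\mu_k'(1+y)^{r_k}\bigr)=1, \]
so it is a convergent series in the $\mu_i'$. Hence $b\in L\gen f$.

In Case~II, write $f=c\,G(\psi,u)$. Some component of positive weight is nonzero. The derivation of \eqref{eq:weier} works over any closed field, and we apply it over $L\gen f$ to $G(\psi,u)-f/c$. Since this quantity is zero, $u$ is a root of a monic polynomial over $L\gen f$.
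\end{proof}

So the operator $\C\gen{\,\cdot\,}$ has the exchange property, and we may speak of bases of closed subfields. The tuple $x_1,\dots,x_d$ is a basis of $K$, since $\partial/\partial x_j$ kills every entry except $x_j$. If $a_1,\dots,a_d$ is any basis of $K$, a vector field killing all the $a_j$ is zero. Hence there are \emph{dual vector fields} $D_j$ with $D_ja_k=\delta_{jk}$.

\subsection{Primitives}

Let $L$ be closed and let $w$ be a tuple of variables. Let $L\{w\}\subseteq L[[w]]$ be the ring of all series
\[ c\,G(\psi,w/\varepsilon), \]
where $G$ converges, $c\in L$, $\varepsilon\in L^\times$, and $\psi$ is a small tuple from $L$. It is stable under termwise differentiation and integration in $w$.

Choose $g_i\in L^\times$ whose values form a basis of $v(L^\times)$, together with a logarithm of each. Let $L^{\log}$ be the polynomial ring over $L$ on symbols $\log g_i$. An element of value zero has its logarithms in $L$. So $L^{\log}$ is independent of the choices and is functorial in $L$. Put
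\[ L\{w\}^{\log}=L\{w\}\otimes_LL^{\log}\subseteq L^{\log}[[w]]. \]
Vector fields act on $K^{\log}$ by $D\log g=Dg/g$, and on series coefficient by coefficient.

\begin{proposition}\label{prop:primitive}
Let $D$ be a vector field with $DL=0$ and $Da=1$, and put $L'=L\gen a$. Then the following sequence is exact:
\[ 0\to L\{w\}^{\log}\to L'\{w\}^{\log}\xrightarrow{D}L'\{w\}^{\log}\to0. \]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:expansion}(2), every $F\in L'\{w\}$ has the form
\[ F=\mu_0\,G(\mu_1,\dots,\mu_k,w/\nu), \]
where $\nu$ is a monomial that lies in $L$ in Case~II. Give the variables $w_j/\nu$ the weight of $1/\nu$. Each coefficient of $F$ is an expansion, so for fixed $b$ the components of $F$ are well defined by Lemma~\ref{lem:expansion}(1).

The component $F_0$ of weight zero lies in $L\{w\}$. Indeed, by \eqref{eq:gordan} it is a finite sum of terms $m_0H(m_1,\dots,m_s)$. Here $m_i=c_iw^{\beta_i}$ with $c_i\in L$, and for $i\geq1$ the element $c_i$ is small whenever $\beta_i=0$.

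The operator $E=bD$ multiplies the component of weight $r$ by $r$. So $EF=0$ forces $F=F_0$. All weights in $F$ lie in $\frac1N\Z$ for some $N$, so dividing the terms of $G$ by their nonzero total weights preserves convergence. Thus $F-F_0=EF'$ for some $F'\in L'\{w\}$ with $F_0'=0$.

In Case~II, $bF$ has no component of weight zero. So $D$ is surjective on $L'\{w\}$, with kernel $L\{w\}$. We conclude because $L'\{w\}^{\log}=L'\{w\}\otimes_LL^{\log}$.

In Case~I, we have shown that $L'\{w\}=L\{w\}\oplus W$, where $E$ is bijective on $W$. Hence
\[ L'\{w\}^{\log}=L\{w\}^{\log}[\log b]\ \oplus\ (W\otimes_LL^{\log})[\log b]. \]
On the first summand, $E$ is differentiation with respect to $\log b$. On the second it is bijective, by induction on the degree in $\log b$. Since $b$ is invertible, the result follows.
\end{proof}

\begin{corollary}\label{cor:constants}\leavevmode
\begin{enumerate}
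\item Let $a_1,\dots,a_d$ be a basis of $K$ with dual vector fields $D_j$. The joint kernel of $D_{e+1},\dots,D_d$ on $K\{w\}^{\log}$ is $\C\gen{a_1,\dots,a_e}\{w\}^{\log}$.
\item Evaluation identifies $K^{\log}$ with the ring of germs of constructible functions along $p$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows by iterating the proposition. In (2), only injectivity is in question. The kernel is an ideal stable under vector fields. If it is nonzero, choose a monic element $P$ whose leading monomial is least for the graded lexicographic order. Applying a vector field lowers the leading monomial, so every vector field kills $P$. By (1), $P$ is a nonzero constant, which is absurd.
\end{proof}

\subsection{Analytic germs}

Straightening a cell gives definable analytic coordinates $(x,t)\in\R^d\times\R^{m-d}$ near $p$ such that $t=0$ along $p$. The Taylor series in $t$ of an analytic function near $p$ has germs along $p$ as its coefficients.

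\begin{lemma}\label{lem:taylor}
If $f$ is real-analytic and almost constructible near $p$, then its Taylor series in $t$ lies in $K\{t\}^{\log}$.
\end{lemma}

\begin{proof}
Let $p_0=p$, regarded as a point over $\R^d$. Inductively, let $p_j$ be the point over $\R^{d+j}$ generated by the sets
\[ \{(y,t_j):y\in A,\ 0<t_j<\varepsilon(y)\}, \]
with $A\in p_{j-1}$ and $\varepsilon$ positive and definable. This is an ultrafilter by o-minimality, and it has dimension $d+j$. Put $K_j=K_{p_j}$. Then $K_j=K_{j-1}\gen{t_j}$, and $v(t_j)$ exceeds every element of $v(K_{j-1}^\times)$. So we are in Case~I with $b=t_j$, and a monomial of nonzero weight is small exactly when its weight is positive.

Write $t'=(t_{j+1},\dots,t_{m-d})$. We show by descending induction on $j$ that the Taylor series of $f$ in $t'$ along $p_j$ lies in $K_j\{t'\}^{\log}$. For $j=m-d$, this holds because $f$ is constructible on a dense definable open set.

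Assume the statement for $j$. The series is a finite sum of terms $\lambda\,(\log t_j)^kF$ with $\lambda\in K_{j-1}^{\log}$ and $F\in K_j\{t'\}$. By Lemma~\ref{lem:expansion}, we can write
\[ F=c\,t_j^{-e}\,G\bigl(\psi,(t_j/\varepsilon)^{1/N},t'/t_j^{e}\bigr),\qquad G(X,Y,Z)=\sum_{i,\beta}g_{i,\beta}(X)Y^iZ^\beta. \]
Here $c$, $\psi$ and $\varepsilon$ come from $K_{j-1}$, with $\psi$ small and $0<\varepsilon\leq1$, and $e,N$ are positive integers.

Fix $\beta$. The coefficient of $t'^\beta$ in $f$ is analytic at $t_j=0$, and expansions in the functions $t_j^r(\log t_j)^k$ are unique. So the Taylor series of $f$ in $(t_j,t')$ is obtained by discarding all terms with $k>0$, and all terms whose exponent of $t_j$ is not a nonnegative integer. What remains of $F$ is
\[ c\,\varepsilon^{-e}\sum_{l\geq0,\ \beta}g_{N(l+e+e|\beta|),\beta}(\psi)\,(t_j/\varepsilon)^l\,(t'/\varepsilon^e)^\beta. \]
The first index of $g$ grows only linearly in $(l,|\beta|)$. Hence this comes from a convergent series and lies in $K_{j-1}\{t_j,t'\}$.
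\end{proof}

Now let $p\in\widetilde{\C^n}$, and let $L=\C\gen{z_1,\dots,z_n}\subseteq K_p$. Renumber the coordinates so that $z'=(z_1,\dots,z_e)$ is a basis of $L$.

\begin{proposition}\label{prop:germs}
There are definable holomorphic functions $h_j(z')$, for $j>e$, such that $w_j=z_j-h_j(z')$ vanishes along $p$. In the coordinates $(z',w)$, Taylor expansion in $w$ gives isomorphisms
\[ \cO_p\cong L\{w\},\qquad\Ol_p\cong L\{w\}^{\log}. \]
Evaluation identifies $\Ol_p$ with the ring of almost constructible holomorphic germs near $p$.
\end{proposition}

\begin{proof}
Extend $z'$ to a basis of $K_p$, with dual vector fields $D_j$. Let $p'$ be the image of $p$ in $\widetilde{\C^e}$. If $h$ is holomorphic near $p'$, the chain rule shows that $D_jh(z')$ equals $(\partial h/\partial z_j)(z')$ for $j\leq e$, and is zero for $j>e$. In particular, if $h(z')$ vanishes along $p$, then so do all derivatives of $h$, and $h=0$ by the identity principle.

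Thus $\cO_{p'}$ is a field and embeds into $K_p$. Its image lies in $L$ by Corollary~\ref{cor:constants}(1). The image contains $z'$ and is stable under convergent series. It is algebraically closed, because the roots of a separable monic polynomial are definable holomorphic functions of the coefficients on a finite definable cover. Therefore $\cO_{p'}=L$, and this supplies the $h_j$.

Let $\tau$ denote Taylor expansion in $w$ along $p$. By the previous paragraphs and the identity principle, $\tau$ is injective on holomorphic germs. Since $L=\cO_{p'}$, every element of $L\{w\}$ is the series of a definable holomorphic germ. Likewise, every element of $L\{w\}^{\log}$ is the series of a germ coming from $\Ol_p$.

Conversely, let $f$ be holomorphic and almost constructible near $p$. Choose real coordinates $(x,t)$ on $\C^e$ adapted to $p'$, and apply Lemma~\ref{lem:taylor} with normal coordinates $(t,\operatorname{Re}w,\operatorname{Im}w)$. Setting $t=0$ and $\operatorname{Im}w=0$ shows that $\tau f\in K_p\{w\}^{\log}$. Its coefficients are holomorphic functions of $z'$, so they are killed by $D_j$ for $j>e$. By Corollary~\ref{cor:constants}, $\tau f\in L\{w\}^{\log}$.

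If $f$ is definable, the coefficients lie in $K_p$, so $\tau f\in L\{w\}$. Thus $\cO_p\cong L\{w\}$ and $\kappa(p)=L$. Lemma~\ref{lem:stalk} now gives $\Ol_p\cong L\{w\}^{\log}$, and the last claim follows.
\end{proof}

\begin{corollary}\label{cor:poincare}
Let $\pi\colon\C^{n+1}\to\C^n$ forget the last coordinate $\xi$. The following sequence is exact:
\[ 0\to\pi^{-1}\Ol\to\Ol\xrightarrow{\partial/\partial\xi}\Ol\to0. \]
\end{corollary}

\begin{proof}
Fix $p$ and put $L=\C\gen{z_1,\dots,z_n}$, so that $\Ol_{\pi(p)}=L\{w\}^{\log}$. If $\xi\notin L$, then $\Ol_p=L\gen\xi\{w\}^{\log}$ and Proposition~\ref{prop:primitive} applies. If $\xi\in L$, then $\Ol_p=L\{w,w_{n+1}\}^{\log}$. The operator is then $\partial/\partial w_{n+1}$, and we integrate termwise.
\end{proof}

The first part of the next statement is a form of Kaiser's complexification theorem \cite{Kai}.

\begin{corollary}\label{cor:analytic}\leavevmode
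\begin{enumerate}
\item A real-analytic, almost constructible function near $p\in\widetilde{\R^m}$ extends to a section of $\Ol$ near $p$ in $\C^m$. In particular it is constructible.
\item Let $q\geq1$. A $\db$-closed $(0,q)$-form near $p\in\widetilde{\C^n}$ with real-analytic constructible coefficients is, near $p$, the $\db$ of a form with such coefficients.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:germs} to $p$ as a point of $\widetilde{\C^m}$. Then $L=K_p$, and we can choose $(z',w)$ to restrict to $(x,t)$ on $\R^m$. Part (1) now follows from Lemma~\ref{lem:taylor} and the identity principle.

For (2), complexify $\C^n=\R^{2n}$ to $\C^n_z\times\C^n_\xi$, with real locus $\xi=\bar z$. By (1), the complex of germs in question is the Koszul complex of the operators $\partial/\partial\xi_j$ on $\Ol_{\C^{2n},p}$. It is exact in positive degrees by $n$ applications of Corollary~\ref{cor:poincare}.
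\end{proof}

\section{The Dolbeault lemma}\label{sec:dolbeault}

Real-analytic forms have no partitions of unity, so we pass to rougher ones. To be precise, $\cE^q(U)$ is the space of $(0,q)$-currents $\omega$ on $U$ such that both $\omega$ and $\db\omega$ are represented by forms with locally bounded constructible coefficients. The link between the two kinds of forms is the Laplacian $\Delta$. Unlike $\db$, it can be inverted on every open set.

\subsection{The Poisson equation}

\begin{lemma}\label{lem:poisson}
Let $U\subseteq\R^m$ be definable and open, with $m\geq2$. For every locally bounded constructible $f$ on $U$, there is a constructible $C^1$ function $u$ on $U$ with $\Delta u=f$ as distributions.
\end{lemma}

\begin{proof}
Let $d(y)$ be the distance from $y$ to $\R^m\setminus U$, and put $\rho(y)=\max(1,|y|,1/d(y))$. By Lemma~\ref{lem:growth}, $|f|\leq C\rho^k$ almost everywhere. Let $N=k+m$, and let $\Phi$ be the Newtonian kernel, which is constructible. Define $H(x,y)$ on $U\times U$ as follows.
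\begin{itemize}
\item If $\rho(y)=1$, put $H=0$.
\item If $\rho(y)=|y|>1$, let $H$ be the Taylor polynomial of degree $N$ of $x\mapsto\Phi(x-y)$ at $x=0$.
\item Otherwise, choose definably a point $y^*\notin U$ nearest to $y$. Let $H$ be the Taylor polynomial of degree $N$ of $\Phi(x-\cdot)$ at $y^*$, evaluated at $y$.
\end{itemize}
Then $H$ is constructible, locally bounded, and harmonic in $x$. For $x$ in a compact set $Q\subseteq U$ and $\rho(y)$ large, Taylor's theorem gives
\[ |\Phi(x-y)-H(x,y)|\leq C_Q\,\rho(y)^{-N-1}. \]
Since $\rho^{-m-1}$ is integrable, the integral
\[ u(x)=\int_U\bigl(\Phi(x-y)-H(x,y)\bigr)f(y)\,dy \]
converges for every $x\in U$. It is constructible by Theorem~\ref{thm:CM}. On any ball relatively compact in $U$, it differs by a harmonic function from the Newtonian potential of $f\cdot1_{\{\rho\leq R\}}$, for large $R$. So $u$ is $C^1$ and $\Delta u=f$.
\end{proof}

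\begin{proposition}\label{prop:smoothing}
Let $U\subseteq\C^n$ be definable and open. Every closed form $\omega\in\cE^q(U)$ differs from a form with real-analytic constructible coefficients by an element of $\db\cE^{q-1}(U)$.
\end{proposition}

\begin{proof}
Let $\iota_j$ be contraction with $\partial/\partial\bar z_j$, and put $\vartheta=4\sum_j\iota_j\,\partial/\partial z_j$. Then $\db\vartheta+\vartheta\db=\Delta$, acting on coefficients. Solve $\Delta u=\omega$ by Lemma~\ref{lem:poisson}. The form $\db u$ is harmonic because $\omega$ is closed. Hence $\omega'=\vartheta\db u$ is real-analytic and almost constructible, and so constructible by Corollary~\ref{cor:analytic}(1). Finally $\omega-\omega'=\db(\vartheta u)$, where $\vartheta u$ is continuous and almost constructible.
\end{proof}

\subsection{Proof of Theorem C}

\begin{proof}
Part (1) follows from Proposition~\ref{prop:germs}, since the o-minimal spectrum is quasi-compact. Combined with Weyl's lemma, the same proposition shows that $\Ol$ is the kernel of $\db$ on $\cE^0$. Exactness in positive degrees can be checked on stalks in a chart. There it follows from Proposition~\ref{prop:smoothing} and Corollary~\ref{cor:analytic}(2).

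Each $\cE^q$ is a module over the sheaf of definable $C^1$ functions. Every finite definable open cover has a subordinate definable $C^1$ partition of unity. To see this, shrink the cover and use the fact that definable closed sets are zero sets of definable $C^1$ functions \cite[4.22]{DM}. So the higher \v Cech cohomology of $\cE^q$ vanishes for every cover of every definable open set, and $\cE^q$ is acyclic.
\end{proof}

\section{Cohomology of algebraic varieties}\label{sec:gaga}

We now prove Theorem~\ref{thm:A}. Its only analytic ingredient is the case of an affine line over an arbitrary base.

\begin{proposition}\label{prop:line}
For every definable open $V\subseteq\C^m$ and every $q$, the natural map
\[ H^q(V,\Ol)[t]\to H^q(V\times\C,\Ol) \]
is an isomorphism, where $t$ is the coordinate on $\C$.
\end{proposition}

\begin{proof}
The map is injective, because the coefficient of $t^k$ is recovered by differentiating $k$ times in $t$ and restricting to $t=0$.

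By Theorem~\ref{thm:C} and Proposition~\ref{prop:smoothing}, a class on $V\times\C$ is represented by a closed real-analytic constructible form $\omega=\alpha+d\bar t\wedge\beta$, where $\alpha$ and $\beta$ do not involve $d\bar t$. By Lemma~\ref{lem:growth}, there is a single $k$ such that $\omega$ and its first derivatives are $O((1+|t|)^k)$, locally uniformly in $z\in V$. For $N=k+3$, consider the weighted Cauchy transform
\[ (\mathsf T\beta)(z,t)=\frac1\pi\int_\C\left(\frac{1+t\bar s}{1+|s|^2}\right)^N\frac{\beta(z,s)}{t-s}\,d\lambda(s), \]
where $\lambda$ is Lebesgue measure. The weight is holomorphic in $t$ and equals $1$ at $t=s$. Hence
\[ \db(\mathsf T\beta)=d\bar t\wedge\beta+\mathsf T(\db_z\beta). \]
Both $\mathsf T\beta$ and $\mathsf T(\db_z\beta)$ are continuous, constructible by Theorem~\ref{thm:CM}, and $O((1+|t|)^N)$ locally uniformly in $z$.

So $\omega$ is cohomologous to $\omega'=\alpha-\mathsf T(\db_z\beta)$. This form is closed and does not involve $d\bar t$, so it is holomorphic in $t$. By Liouville's theorem, $\omega'=\sum_{j\leq N}\omega_jt^j$. The $\omega_j$ are closed forms on $V$, and they are continuous and constructible by Lagrange interpolation.
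\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The functor $\cF\mapsto\cF^{\log}$ is pullback along a morphism of ringed sites $(X^{\df},\Ol)\to(X,\cO_X)$. This morphism is flat, by the exactness of definabilization \cite[Theorem~3.1]{BBT} and Lemma~\ref{lem:stalk}. Part (1) is the case $Y=\operatorname{Spec}\C$ of (2). We prove (2) in four steps.

First, (2) holds for closed immersions, by Lemma~\ref{lem:stalk}.

Second, let $f$ be a coordinate projection $\A^{m+n}\to\A^m$. For $\cF=\cO$, iterate Proposition~\ref{prop:line} and sheafify. This gives $f^{\df}_*\Ol=\Ol[t_1,\dots,t_n]$ and $R^qf^{\df}_*\Ol=0$ for $q>0$, as required. A coherent sheaf on affine space has a finite free resolution, so (2) holds for it. Both sides commute with filtered colimits, so (2) holds for quasi-coherent sheaves.

Third, let $X$ and $Y$ be affine. Choose closed immersions $j\colon Y\to\A^m$ and $i\colon X\to\A^{m+n}$ under which $f$ is induced by the projection. The functor $j^{\df}_*$ is exact and detects isomorphisms, so the first two steps give (2).

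Finally, the statement is local on $Y$, so we may assume that $Y$ is affine. A finite affine cover of $X$ has affine intersections, and we conclude by Mayer--Vietoris.

For (3), let $A,B\in D^b(\operatorname{Coh}X)$. Locally $A$ has a resolution, bounded above, by free modules of finite rank. By flatness it follows that
\[ R\mathcal Hom(A,B)^{\log}\cong R\mathcal Hom(A^{\log},B^{\log}). \]
The complex $R\mathcal Hom(A,B)$ is bounded below with coherent cohomology sheaves. Applying (1) to these sheaves shows that the two sides of the comparison have the same hypercohomology.
\end{proof}

\section{Cohomology vanishing}\label{sec:vanishing}

In this section we prove Theorem~\ref{thm:B}. After a change of embedding, everything reduces to the complement of a family of hyperplanes.

\subsection{Complements of hyperplanes}

We use the weighted Koppelman formula of Berndtsson and Andersson \cite{BA}, in the form given in \cite{And} and \cite{Got}. Let $\Omega\subseteq\C^n$ be open, and let $s\colon\Omega\times\Omega\to\C^n$ be a $C^1$ function of $(z,\zeta)$. Put
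\[ g=1-s\cdot(\zeta-z),\qquad\sigma=\frac1{2\pi i}\sum_js_j\,d\zeta_j,\qquad\mathsf b=\frac1{2\pi i}\sum_j\frac{\bar\zeta_j-\bar z_j}{|\zeta-z|^2}\,d\zeta_j. \]
For $N>n$, with $\db$ acting on both variables, define
\[ \mathsf K=\sum_{j=0}^{n-1}\binom Njg^{N-j}(\db\sigma)^j\wedge\mathsf b\wedge(\db\mathsf b)^{n-1-j},\qquad\mathsf P=\binom Nng^{N-n}(\db\sigma)^n. \]
Then every compactly supported Lipschitz $(0,q)$-form $\phi$ on $\Omega$ satisfies
\begin{equation}\label{eq:koppelman}
\phi=\db\int_\zeta\mathsf K\wedge\phi+\int_\zeta\mathsf K\wedge\db\phi+\int_\zeta\mathsf P\wedge\phi
\end{equation}
as currents, with the usual sign conventions for fiber integration. The references treat smooth $s$ and $\phi$, and the stated version follows by mollification. If $s$ is holomorphic in $z$, then $\mathsf P$ contains no $d\bar z_j$, so the last term vanishes for $q\geq1$.

\begin{proposition}\label{prop:hyperplanes}
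Let $T$ be a compact definable set of affine-linear functions on $\C^n$, and let $\Omega=(\C^n)_T$. Then $H^q(\Omega,\Ol)=0$ for $q>0$.
\end{proposition}

\begin{proof}
We may assume that $1\in T$. The function $\mu(\zeta)=\min_{\lambda\in T}|\lambda(\zeta)|$ is definable, Lipschitz, at most $1$, and positive exactly on $\Omega$. So $\rho(\zeta)=(1+|\zeta|)/\mu(\zeta)$ is proper on $\Omega$, and $|\nabla\rho|\leq C\rho^2$ almost everywhere.

Choose definably, for each $\zeta\in\Omega$, an element of $T$ attaining the minimum. This choice is $C^1$ on each cell of a $C^1$ cell decomposition, and each cell is a definable $C^1$ retract of an open neighborhood. We obtain a finite definable open cover $(W_i)$ of $\Omega$ and definable $C^1$ maps $W_i\to T$, $\zeta\mapsto\lambda_{i,\zeta}$, with $|\lambda_{i,\zeta}(\zeta)|<2\mu(\zeta)$. Let $(\chi_i)$ be a subordinate definable $C^1$ partition of unity, and put
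\[ g_1=\sum_i\chi_i(\zeta)\frac{\lambda_{i,\zeta}(\zeta)}{\lambda_{i,\zeta}(z)},\qquad g=g_1\cdot\frac{1+z\cdot\bar\zeta}{1+|\zeta|^2}. \]
Writing $\lambda'\in\C^n$ for the linear part of $\lambda$, we have $g=1-s\cdot(\zeta-z)$ with
\[ s=-\sum_i\chi_i(\zeta)\frac{\lambda'_{i,\zeta}}{\lambda_{i,\zeta}(z)}+g_1\,\frac{\bar\zeta}{1+|\zeta|^2}. \]
This $s$ is definable, $C^1$, and holomorphic in $z$.

Let $z$ range over a compact set $Q\subseteq\Omega$. Then $|\lambda(z)|$ is bounded below uniformly in $\lambda\in T$, so $|g|\leq C_Q/\rho(\zeta)$. Applying Lemma~\ref{lem:growth} to the derivatives of $\chi_i$ and $\lambda_{i,\zeta}$ gives $|\db\sigma|\leq C_Q\rho(\zeta)^k$, with $k$ independent of $Q$. Therefore
\[ |\mathsf K|\leq C_Q\,\rho(\zeta)^{n+nk-N}\bigl(1+|\zeta-z|^{1-2n}\bigr). \]

Represent a class of degree $q>0$ by a closed real-analytic constructible form $\omega$. By Lemma~\ref{lem:growth}, $|\omega|$ is bounded by a constant times a power of $\rho$. Take $N$ large, and apply \eqref{eq:koppelman} to $\phi=\chi(\rho/R)\,\omega$, where $\chi$ is a smooth compactly supported function equal to $1$ on $[0,1]$. As $R\to\infty$, the estimate on $\mathsf K$ shows that the middle term tends to zero and that $\int\mathsf K\wedge\phi$ converges, both locally uniformly. Hence $\omega=\db u$ with $u=\int_\zeta\mathsf K\wedge\omega$. The form $u$ is continuous, and it is constructible by Theorem~\ref{thm:CM}. We conclude by Theorem~\ref{thm:C}.
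\end{proof}

\subsection{Proof of Theorem B}

\begin{proof}
Choose a basis for the span of $T$ and adjoin it to the coordinates of $X\subseteq\C^n$. This does not change the definable structure on bounded sets, or on all of $X$ in the algebraic case. So we may assume that $T$ consists of affine-linear functions on $\C^n$.

If $U$ is bounded, choose a ball $B=\{|z|<R\}$ containing $\overline U$, and add to $T$ the functions $1-z\cdot a$ with $|a|\leq1/R$. This intersects $(\C^n)_T$ with $B$. In either case, $U$ is open and closed in $X\cap\Omega$, where $\Omega=(\C^n)_T$. By Lemma~\ref{lem:stalk}, we may push $\cF$ forward to $\C^n$ and assume that $U=\Omega$.

The sheaf $\cF$ has a resolution of any prescribed length by free modules of finite rank. In the algebraic case it exists on $\A^n$, and it stays exact on the definable site by \cite[Theorem~3.1]{BBT}. In the analytic case it exists near $\overline B$ by Cartan's theorem~A. Its matrices are definable on $B$, and it is exact on the definable site because analytification is exact and faithful \cite[Theorem~2.27]{BBT}. By flatness it stays exact after tensoring with $\Ol$. If $\cF_k$ is the $k$-th syzygy, Proposition~\ref{prop:hyperplanes} gives
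\[ H^q(\Omega,\cF^{\log})\cong H^{q+k}(\Omega,\cF_k^{\log})\qquad(q>0), \]
and the right side is zero for $k\geq2n$.

It remains to check the examples. For (2), take $T=\{1-af_j:|a|\leq1,\ 1\leq j\leq k\}$. For the others, let $X$ be a connected manifold and $E$ a finite-dimensional normed space of holomorphic functions on $X$, with Euclidean norm. Let $T$ be the set of $f\in E$ of norm one having no zero on $U$. It is definable, and compact by Hurwitz's theorem. If every point of $\partial U$ is a zero of some member of $T$, then $U$ is a union of components of $X_T$.

In (1), this holds with $E$ the space of affine-linear functions. In (3), Forn\ae ss's embedding theorem \cite{For} gives a holomorphic map $\psi$ from a Stein neighborhood of $\overline U$ to some $\C^N$, and a convex domain $C\subseteq\C^N$, with $\psi(U)\subseteq C$ and $\psi(\partial U)\subseteq\partial C$. We take $X$ to be this neighborhood, and $E$ to be spanned by $1$ and the components of $\psi$.
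\end{proof}

\section{Comments on the main theorems}\label{sec:comments}

\subsection{Consequences}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Logarithms of units are definable in $\Rexp$. So the map from $\Ran$-definable cohomology to $\Rexp$-definable cohomology factors through the cohomology of $\cF^{\log}$. This proves (1).

For (2), faithful flatness gives an exact sequence
\[ 0\to\cF^{\df}\to\cF^{\log}\to\cF^{\log}/\cF^{\df}\to0. \]
By Theorem~\ref{thm:A}, the composite $H^q(X,\cF)\to H^q(X^{\df},\cF^{\df})\to H^q(X^{\df},\cF^{\log})$ is an isomorphism for every $q$. So the long exact sequence breaks into split short exact sequences. The second summand is the kernel of the map to $H^q(X^{\df},\cF^{\log})$, and therefore vanishes in $\Rexp$.
\end{proof}

The usual applications of theorem~B now have tame versions. In these, the data need not extend to the boundary of $U$.

\begin{corollary}
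Let $U\subseteq\C^n$ be a basic open set.
\begin{enumerate}
\item If $f_1,\dots,f_k\in\cO(U)$ have no common zero, then $\sum f_jg_j=1$ for some constructible holomorphic functions $g_j$ on $U$.
\item Let $Z\subseteq\C^n$ be a closed analytic subspace, algebraic if $U$ is unbounded. Every definable holomorphic function on $Z\cap U$ extends to a constructible holomorphic function on $U$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), the Koszul complex of the $f_j$ over $\Ol$ is exact and has acyclic terms, so it is exact on global sections. For (2), apply Theorem~\ref{thm:B} to the ideal sheaf of $Z$.
\end{proof}

\begin{remark}
By Corollary~\ref{cor:main}, Zariski cohomology and $\Ran$-definable cohomology have the same image in $\Rexp$-definable cohomology. For coherent $\cF$ and $q\leq1$, the full faithfulness in \cite{BBT} shows that this image is a copy of $H^q(X,\cF)$. We do not know whether the same is true for $q\geq2$.
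\end{remark}

\subsection{Sharpness of hypotheses}

On a curve, logarithms are needed only at punctures \cite{Dem}. In dimension two they are needed on the simplest domains.

\begin{proposition}
We have $H^1(\D^2,\cO)\neq0$.
\end{proposition}

\begin{proof}
Realize the bidisk as $U=\{|z|<1,\ |w-1|<1\}$, and cover it by $U_1=\{|z|<2|w|\}$ and $U_2=\{|z|>|w|\}$. On the overlap, $|z/w|$ lies between $1$ and $2$. So $\log w$ on $U_1$ and $\log z$ on $U_2$ glue to a section of $\Ol/\cO$. If $H^1(U,\cO)=0$, it lifts to some $F\in\Ol(U)$.

Put $F_1=F-\log w=\sum_ka_k(w)z^k$. This function is definable on $U_1$, so each $a_k$ is definable. By Lemma~\ref{lem:growth} and Cauchy's estimates, $|a_k(w)|\leq C2^kw^{-N}$ for $w\in(0,1)$. Hence, as $w\to0^+$,
\[ F_1(\sqrt w,w)=\sum_{k\leq2N}a_k(w)w^{k/2}+O(1). \]
On the other hand $(\sqrt w,w)\in U_2$, so $F_1(\sqrt w,w)+\frac12\log w$ is definable. Then $\log w$ differs from a definable function by a bounded one. This is impossible, since definable germs have Puiseux expansions.
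\end{proof}

Next, the Levi problem has a negative answer in this setting.

\begin{proposition}
Let $\alpha$ be an irrational real number. The domain
\[ U=\{(z,w):1<|z|<2,\ |w|<|z|^\alpha\} \]
is bounded, definable and pseudoconvex. Some class in $H^1(U,\cO)$ remains nonzero in $\Rexp$. In particular, $H^1(U,\Ol)\neq0$.
\end{proposition}

\begin{proof}
The function $r^\alpha$ is restricted analytic on $[1,2]$, and $\alpha\log|z|$ is harmonic. This proves the first assertion. Fix $s_0\in(0,\log2)$ and put $(z_0,w_0)=(e^{s_0},e^{\alpha s_0})\in\partial U$. Consider the cocycle $1/((z-z_0)(w-w_0))$ for the cover by $\{z\neq z_0\}$ and $\{w\neq w_0\}$. Suppose it equals $h_1-h_2$, with $h_1,h_2$ definable in $\Rexp$. Then $g=(z-z_0)h_1$ extends holomorphically to $U$, and $g(z_0,w)=1/(w-w_0)$.

The function $G(s,u)=g(e^s,ue^{\alpha s})$ is holomorphic for $0<\operatorname{Re}s<\log2$ and $|u|<1$. For $k\in\Z$, the slice at $s_k=s_0+2\pi ik$ has a pole at $u_k=e^{-2\pi ik\alpha}$. Let $R_k(s)$ be the radius of convergence of $G(s,\cdot)$ at $u_k/2$. Then $R_k\geq1/2$, with equality at $s_k$.

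By the Cauchy--Hadamard formula, the upper semicontinuous regularization of $-\log R_k$ is subharmonic, and it agrees with $-\log R_k$ almost everywhere. It attains its maximum, so it is constant. Thus, for almost every $s$, the function $G(s,\cdot)$ is singular at all of the infinitely many points $u_k$. But a holomorphic function on a disk that is definable in $\Rexp$ has only finitely many boundary singularities \cite[Proposition~3.9]{Dem}.
\end{proof}

Finally, the restriction on the sheaf cannot be dropped. The example uses varying monodromy, as in \cite{EK}.

\begin{proposition}
There is a definable line bundle $\cM$ on $\mathbb G_m^2$ with $H^1(\mathbb G_m^2,\cM^{\log})\neq0$.
\end{proposition}

\begin{proof}
Use coordinates $(x,z)$. Cover the $z$-line by three sectors, and let $\cM$ have transition functions $1$, $1$ and $x$. Its sections are multivalued functions with monodromy $x$ around $z=0$. By \cite[Proposition~5.4]{Dem}, the restriction of $\cM$ to $x=2$ has no nonzero section in any o-minimal structure. So a global section of $\cM^{\log}$, being definable in $\Rexp$, is divisible by every power of $x-2$. Hence $H^0(\cM^{\log})=0$.

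The restriction of $\cM$ to $Z=\{x=1\}$ is trivial, which gives an exact sequence
\[ 0\to\cM^{\log}\xrightarrow{x-1}\cM^{\log}\to\Ol_Z\to0. \]
The section $1$ of $\Ol_Z$ does not lift, so its coboundary is nonzero.
\end{proof}

\end{document}
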